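\documentclass[parskip=half]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label={(\roman*)}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\PSp}{PSp}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bX}{\mathbb X}
\newcommand{\bD}{\mathbb D}
\newcommand{\ii}{\mathrm i}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fc}{\mathfrak c}
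\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title{Higher Teichm\"uller spaces without positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simple Lie group of Hermitian type, not locally isomorphic to $\SL(2,\bR)$, and let $\Gamma$ be the fundamental group of a sphere with at least three cone points, all of large order. We show that $\Hom(\Gamma,G)$ has connected components which consist entirely of faithful Anosov representations, contain Zariski dense representations, and are neither positive nor maximal. For triangle groups they give compact components of the character variety of positive dimension. We also obtain components of Anosov representations in the relative character varieties of planar surfaces with boundary.
\end{abstract}
\tableofcontents

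\section{Introduction}

Let $\Gamma$ be a cocompact Fuchsian group and $G$ a simple real Lie group. By a \emph{higher Teichm\"uller space} we mean a connected component of $\Hom(\Gamma,G)$, or its image in the character variety, all of whose points are discrete and faithful.

Two families were found first: Hitchin components \cite{Hit92,Lab06,FG} and spaces of maximal representations \cite{BIW}. Burelle and Treib \cite{BT1,BT2} showed that, on surfaces with boundary, both come from one construction, that of Schottky groups for a partial cyclic order on a flag manifold. The $\Theta$-positivity of Guichard and Wienhard \cite{GW} is a general framework for such orders, and positive representations form higher Teichm\"uller spaces \cite{GLW,BP,BGLPW}. The theory extends to orbifolds and to general Fuchsian groups \cite{ALS,BGLPW,FTWZ}. Positivity is widely expected to be the only source of higher Teichm\"uller spaces. For closed surfaces, the conjecture that each of them is positive or maximal is formulated in \cite{BCGGO}.

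The purpose of this paper is to show that there is a second source once cone points or boundary components are allowed. For $k\geq3$, put
\[\Gamma=\Gamma(p_1,\dots,p_k)=\langle c_1,\dots,c_k\mid c_1^{p_1}=\dots=c_k^{p_k}=c_1\cdots c_k=1\rangle,\qquad |\chi|=k-2-\sum_i\frac1{p_i}.\]
Throughout, $G$ is a connected noncompact simple Lie group of Hermitian type with trivial center, other than $\PSL(2,\bR)$. We denote by $P$ the parabolic subgroup which normalizes the highest restricted root space. For $\PU(p,q)$ and $\PSp(2n,\bR)$, it is the stabilizer of an isotropic line.

\begin{Thm}\label{thm:main}
For every such $G$ and every $k\geq3$ there is $p_0$ such that, for all $p_1,\dots,p_k\geq p_0$, the space $\Hom(\Gamma,G)$ has a connected component $\mathcal C$ with the following properties.
\begin{enumerate}
\item Every representation in $\mathcal C$ is faithful and $P$-Anosov, hence discrete.
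\item $\mathcal C$ contains Zariski dense representations. Near them, the character variety is a manifold of dimension $(k-2)\dim G-k\rk G_\bC>0$.
\item No representation in $\mathcal C$ is maximal or positive.
\item If $k=3$, the image of $\mathcal C$ in the character variety is compact.
\end{enumerate}
\end{Thm}

The theorem includes the rank one groups $\PU(n,1)$, for which it gives entire components of convex cocompact representations. For $\PU(2,1)$ these components of the character variety are homeomorphic to $\bC^{k-3}\times\mathbb{CP}^{2k-5}$. Moreover, no invariant partial cyclic order on the flag manifold makes the boundary maps of the Zariski dense representations increasing (Appendix~\ref{app}).

The new components are defined by numerical conditions. The group $G$ contains a copy $L$ of $\SL(2,\bR)$ attached to a long root, and a compact group $C$ which commutes with $L$ and contains a distinguished central circle (Section~\ref{sec:lie}). We identify this circle with the unit complex numbers. Let $R(\theta)\in L$ be the rotation of angle $\theta$, and let $\tau$ be the Toledo invariant, normalized to equal $|\chi|$ on Fuchsian representations into $L$.

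\begin{Def}
A tuple $t=(t_1,\dots,t_k)$ of unit complex numbers is \emph{admissible} if
\[t_i^2=e^{-2\pi\ii b_i}\quad\text{with}\quad b_i>0,\quad b_1+\dots+b_k=1.\]
A representation $\rho:\Gamma\to G$ is \emph{$\eps$-extremal} for $t$ if
\begin{itemize}
\item $p_i>1/\eps$ for all $i$;
\item $\rho(c_i)$ is conjugate to $R(2\pi/p_i)u_i$, where $u_i\in C$ and $\|\Ad u_i-\Ad t_i\|<\eps$;
\item $\tau(\rho)>|\chi|-\eps$.
\end{itemize}
\end{Def}

If $G$ has real rank $r$, maximal representations have $|\tau|=r|\chi|$. In higher rank, the last condition is therefore far weaker than maximality.

Write $\ell_\rho(\gamma)$ for the translation length of $\rho(\gamma)$. Write $\alpha_\rho(\gamma)$ for the value on its Jordan projection of the simple root defining $P$, scaled to have norm one. Let $\cT(\Gamma)$ be the Teichm\"uller space of $\Gamma$.

\begin{Thm}\label{thm:criterion}
Let $t$ be admissible. There are $\eps>0$ and $M\geq1$, depending only on $G$ and $t$, such that every $\eps$-extremal representation $\rho$ is faithful and $P$-Anosov, and satisfies $\tau(\rho)\leq|\chi|$. Moreover, there is $j\in\cT(\Gamma)$ such that
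\begin{equation}\label{eq:lengths}
M^{-1}\ell_j(\gamma)\leq\alpha_\rho(\gamma)\leq\ell_\rho(\gamma)\leq M\ell_j(\gamma)\qquad\text{for all }\gamma\in\Gamma.
\end{equation}
\end{Thm}

Since the constants do not depend on the orders $p_i$, we can pass to free groups. A \emph{relative representation variety} is the space of representations with prescribed conjugacy classes on the boundary.

\begin{Thm}\label{thm:boundary}
Let $S$ be a sphere with $k\geq3$ holes and boundary loops $c_1,\dots,c_k$, and let $t$ be admissible. Let $\mathcal U\subset\Hom(\pi_1S,G)$ be the set of $\rho$ such that
\begin{itemize}
\item $\rho(c_i)$ is conjugate to $l_iu_i$, where $l_i\in L$ has trace $>2$, $u_i\in C$ and $\|\Ad u_i-\Ad t_i\|<\eps$;
\item $\tau(\rho)>k-2-\eps$.
\end{itemize}
For small $\eps$, the set $\mathcal U$ is open, is a union of components of relative representation varieties, and consists of $P$-Anosov representations. It is nonempty if $t_1\cdots t_k=(-1)^k$, and its Zariski dense points are not maximal.
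\end{Thm}

\begin{Rem}
The constant $\eps$ comes from a compactness argument and is not explicit. Genus zero is essential to the proofs, and the theorems do not bear on the conjecture for closed surfaces without cone points.
\end{Rem}

The proof studies equivariant harmonic maps $f$ from $\bH^2$ to the symmetric space. The conjugacy classes of the $\rho(c_i)$ force the minors of $\partial f$ to vanish to high order at the cone points, and this forces $\partial f$ to have rank one. The number $|\chi|-\tau$ then measures, in $L^2$, how far a minimal surface is from an orbit of $L$. The main point is to turn this into a pointwise bound which is uniform over the whole Teichm\"uller space. This is possible because every simple closed curve on a sphere separates. Its normal holonomy is thus nearly determined by the cone points which it encloses, and has no fixed vector. The uniform bound makes the Anosov condition closed as well as open.

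Several ideas come from earlier work. Deroin and Tholozan \cite{DT} found compact components of relative character varieties of punctured spheres. Mondello \cite{Mon} and Tholozan--Toulisse \cite{TT} obtained such components by choosing parabolic weights which force part of the Higgs field to vanish. The condition $\sum b_i=1$ is borrowed from that setting, where simple closed curves have zero translation length. The Milnor--Wood inequality involving the rank of the Higgs field is due to \cite{BGG,BGR}. Minimizing energy over a component is Hitchin's method \cite{Hit87,Sim}.

Discrete non-maximal representations in $\PU(2,1)$ were constructed in \cite{GP} for punctured surfaces, and in two-dimensional families for triangle groups in \cite{BG}. Minimal surfaces in the complex hyperbolic plane, including almost-Fuchsian ones, are studied in \cite{LM,Bro}. In higher rank, non-positive Anosov representations appear for instance in \cite{Fil,YZ}, and rigid examples such as the hypergeometric groups of \cite{Fil} give isolated points of relative character varieties. The new feature of Theorem~\ref{thm:main} is that it controls entire components of positive dimension, for every $G$ and every $k$.

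\section{Preliminaries}

\subsection{Hermitian Lie groups}\label{sec:lie}

Let $\fg=\fk\oplus\fp$ be a Cartan decomposition and $\bX=G/K$ the symmetric space, with base point $o$. Write $\fp_\bC=\fp^+\oplus\fp^-$, where $\fp^+=T^{1,0}_o\bX$. Let $s\in\ii\fk$ be the element acting by $\pm1$ on $\fp^\pm$. Let $x\mapsto x^*$ be the antilinear map of $\fg_\bC$ equal to $-1$ on $\fk$ and to $1$ on $\fp$.

Let $\gamma_1,\dots,\gamma_r$ be Harish-Chandra's strongly orthogonal roots in $\fp^+$, starting from the highest root. Choose root vectors $e_m$ such that $h_m=[e_m,e_m^*]$ is the coroot. Normalize the invariant form $B$ by $B(e_1,e_1^*)=1$, so that $B(h_m,\cdot)=\gamma_m$ on the Cartan subalgebra. Put $\langle x,y\rangle=B(x,y^*)$. We give $\bX$ the metric $2B|_\fp$ and denote its K\"ahler form by $\omega$.

We use the following standard facts \cite{FK}.
\begin{itemize}
\item Every $v\in\fp^+$ is $K$-conjugate to a vector $\lambda_1e_1+\dots+\lambda_me_m$ with positive coefficients. The integer $m$ is the \emph{rank} of $v$.
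\item The eigenvalues of $H_m=h_1+\dots+h_m$ on $\fp^+$ lie in $\{0,1,2\}$.
\item The $K_\bC$-module $\mathrm{Sym}^m\fp^+$ has an irreducible summand $W_m$ of highest weight $\gamma_1+\dots+\gamma_m$. Let $\Delta_m(v)$ be the projection of $v^m$ to $W_m$. Then $\Delta_m(\lambda_1e_1+\dots+\lambda_me_m)$ is a nonzero highest weight vector.
\end{itemize}
For $\PU(p,q)$, the vector $\Delta_m(v)$ is the collection of $m\times m$ minors of the matrix $v$.

Put $e=e_1$, $h=h_1$ and $\zeta=2s-h$. Then
\[\fp^+=V_0\oplus V_1\oplus V_2,\qquad V_0=\bC e,\]
where $\zeta$ acts on $V_\nu$ by $\nu$ and $h$ acts by $2-\nu$. Since $G\neq\PSL(2,\bR)$, we have $V_1\neq0$.

The span of $e,h,e^*$ is the complexified Lie algebra of a subgroup $L\cong\SL(2,\bR)$. The orbit $\bD=L\cdot o$ is a totally geodesic holomorphic disc of curvature $-1$, on which $R(\theta)=\exp(\ii\theta h/2)$ is the rotation of angle $\theta$. Let $C$ be the identity component of the stabilizer of $e$ in $K$. It commutes with $L$ and fixes $\bD$ pointwise. The centralizer of $\zeta$ in $\fg$ is $\fl\oplus\fc$.

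We identify $t=e^{\ii\theta}$ with the central element $\exp(\ii\theta\zeta)$ of $C$, which acts on $V_\nu$ by $t^\nu$. With this convention, $R(2\pi)=-1$.

\begin{Lem}\label{lem:weights}
The eigenvalues of $\zeta$ on $W_m$ are at least $2m-2$.
\end{Lem}
\begin{proof}
The element $s$ acts by $m$. The coroot $h$ is dominant and takes the value $2$ on the highest weight, so its eigenvalues are at most $2$.
\end{proof}

\begin{Lem}\label{lem:perturb}
\begin{enumerate}
\item Let $l\in L$ have trace at least $2$, and let $u\in C$ be close to a point $t\neq\pm1$ of the circle. Every element of $G$ near $lu$ can be written $gl'u'g^{-1}$, where $(g,l',u')\in G\times L\times C$ is near $(1,l,u)$ and depends analytically on the element.
\item Let $y_1\cdots y_k=1$, and suppose that the $y_i$ have no common nonzero fixed vector in $\fg$. If $y_i'$ is close enough to $y_i$, there are $g_i$ near $1$ with $\prod_i g_iy_i'g_i^{-1}=1$.
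\end{enumerate}
\end{Lem}
\begin{proof}
(i) The eigenvalues of $\Ad l$ are positive. Those of $\Ad u$ on $\mathfrak m=(\fl\oplus\fc)^\perp$ have modulus one and differ from $1$. Hence $\Ad(lu)-1$ is invertible on $\mathfrak m$, and $(x,l',u')\mapsto e^xl'u'e^{-x}$ is a local diffeomorphism $\mathfrak m\times L\times C\to G$.

(ii) Consider the differential at the identity of $(g_i)\mapsto\prod g_iy_ig_i^{-1}$. The orthogonal complement of its image is the space of common fixed vectors \cite{Wei}. So the implicit function theorem applies.
\end{proof}

\subsection{Harmonic maps and the Toledo invariant}

We orient so that each $j\in\cT(\Gamma)$ sends $c_i$ to a rotation of angle $+2\pi/p_i$. Let $X=j(\Gamma)\backslash\bH^2$ and let $\cK$ be its canonical bundle. Bundles and sections on the orbifold $X$ are $\Gamma$-equivariant objects on $\bH^2$. Standard results on closed surfaces apply equivariantly on a finite normal cover. In a local coordinate $z$, we write the hyperbolic metric as $4g|dz|^2$, so that $(\log g)_{z\bar z}=2g$.

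The Toledo invariant of $\rho:\Gamma\to G$ is
\[\tau(\rho)=\frac1{2\pi}\int_Xf^*\omega,\]
where $f:\bH^2\to\bX$ is any smooth equivariant map. It is proportional to the degree of $f^*T^{1,0}\bX$, so it is locally constant in $\rho$. The conjugacy classes of the finite order elements $\rho(c_i)$ are locally constant too. Therefore \emph{the $\eps$-extremal representations form a union of components of $\Hom(\Gamma,G)$.}

The map $f$ reduces the flat $G$-bundle to $K$, and splits the flat connection as
\[D=\nabla+\Phi,\qquad \Phi=\varphi\,dz+\varphi^*d\bar z,\qquad\varphi=\varphi_++\varphi_-,\]
with $\varphi_\pm$ taking values in $\fp^\pm$. We have $f^*\omega=4(|\varphi_+|^2-|\varphi_-|^2)\,dx\,dy$. Omitting $dx\,dy$ from integrals,
\begin{equation}\label{eq:toledo}
\pi\tau(\rho)=\int_X2|\varphi_+|^2-2|\varphi_-|^2.
\end{equation}
An equivariant harmonic map exists if and only if $\rho$ is reductive \cite{Cor}. It satisfies Hitchin's equations
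\begin{equation}\label{eq:hitchin}
\nabla_{\bar z}\varphi=0,\qquad[\nabla_z,\nabla_{\bar z}]=-[\varphi,\varphi^*]=-[\varphi_+,\varphi_+^*]-[\varphi_-,\varphi_-^*].
\end{equation}
We call $f$ \emph{minimal} if it is harmonic and its Hopf differential $B(\varphi,\varphi)\,dz^2$ vanishes.

Let $\sigma\,dz^m$ be a nonzero holomorphic section of $\mathcal W\otimes\cK^m$, where $\mathcal W$ is associated with a unitary representation of $K$. Let $\beta_\sigma\,dz$ be the second fundamental form of the line subbundle spanned by $\sigma$. Outside the zeros of $\sigma$, equation \eqref{eq:hitchin} gives the Bochner formula
\begin{equation}\label{eq:bochner}
(\log|\sigma|^2)_{z\bar z}=\frac{\langle[\varphi,\varphi^*]\sigma,\sigma\rangle}{|\sigma|^2}+|\beta_\sigma|^2.
\end{equation}
The Poincar\'e--Lelong formula reads
\begin{equation}\label{eq:PL}
\int_{\{\sigma\neq0\}}(\log|\sigma|^2)_{z\bar z}=\pi\big(m|\chi|-Z(\sigma)\big).
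\end{equation}
Here $Z(\sigma)$ is the number of zeros on $X$, a zero of order $n$ above a cone point of order $p$ counting as $n/p$.

The next lemma is the orbifold form of a result of Hitchin and Simpson. We include the short proof.

\begin{Lem}\label{lem:start}
Fix $j\in\cT(\Gamma)$. Every component of $\Hom(\Gamma,G)$ contains a representation with an equivariant minimal map.
\end{Lem}
\begin{proof}
Minimize the energy $\int_XB(\Phi\wedge*\Phi)$ over all pairs $(\rho,f)$ with $\rho$ in the component. Running the heat flow for unit time does not increase the energy, and makes a minimizing sequence uniformly Lipschitz \cite{ES}. After conjugation, a subsequence converges to a minimizer $(\rho,f)$. Then $f$ is harmonic, and the Zariski closure $G'$ of $\rho(\Gamma)$ is reductive. Composing with a nearest point projection, we may assume that $f$ takes values in a totally geodesic $G'$-orbit. Thus $D$ is a flat $G'$-connection.

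A nonzero $\Gamma$-fixed vector in $\fg'$ would give an infinite abelian quotient of $G'$. This is impossible, since $\Gamma$ has finite abelianization. By duality $H^2(\Gamma,\fg')=0$, so every $D$-closed $\fg'$-valued one-form $a$ is tangent to a path of flat connections \cite{Wei}. By minimality, $\int B(a\wedge*\Phi)=0$ for all such $a$. The form $*\Phi$ is $D$-closed because $f$ is harmonic, so Poincar\'e duality gives $*\Phi=D\xi$. In components,
\[\nabla\xi_\fk+[\Phi,\xi_\fp]=0,\qquad\nabla\xi_\fp+[\Phi,\xi_\fk]=*\Phi.\]
Pair the second equation with $\nabla\xi_\fp$ and integrate by parts, using the first equation and $d_\nabla\Phi=d_\nabla{*\Phi}=0$. This gives $\|\nabla\xi_\fp\|^2+\|[\Phi,\xi_\fp]\|^2=0$. Hence $-\ii\varphi=[\varphi,\xi_\fk]$, and $B(\varphi,\varphi)=0$ by invariance of $B$.
\end{proof}

\subsection{Anosov representations}

The restricted root system of $G$ has type $C_r$ or $BC_r$, so its opposition involution is trivial. The geodesics of $\bD$ point along an extremal ray of the Weyl chamber, and $P$ is the corresponding parabolic subgroup. Let $\alpha$ be the simple root which does not vanish on this ray, scaled to have norm one. Let $\vec d$ be the chamber-valued distance on $\bX$. We use three results.

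\begin{enumerate}[label=(A\arabic*)]
\item A representation of a hyperbolic group is $P$-Anosov if and only if $\alpha_\rho(\gamma)\geq c|\gamma|_\infty-c'$ for some $c,c'>0$, where $|\cdot|_\infty$ is the stable word length \cite{KP}. Such representations form an open set and are quasi-isometric embeddings \cite{Lab06,GW12}.
\item There are $R_0,c,c'>0$ with the following property. Suppose that, on every interval of length $R_0$, a path $q:\bR\to\bX$ stays within distance $1$ of a unit speed geodesic in a translate of $\bD$. Then $\alpha\big(\vec d(q(a),q(b))\big)\geq c|a-b|-c'$ for all $a,b$. This is a case of the local-to-global principle for Morse quasigeodesics \cite{KLP}.
\item A reductive Anosov representation of $\Gamma$ has an equivariant minimal map for some $j\in\cT(\Gamma)$. Indeed, the energy is proper on the Teichm\"uller space of a surface subgroup \cite{Lab08}, hence on the closed subset $\cT(\Gamma)$. At a minimum on $\cT(\Gamma)$, the Hopf differential is $\Gamma$-invariant and annihilates all invariant Beltrami differentials, so it vanishes.
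\end{enumerate}

\section{Harmonic maps of extremal representations}

In this section we fix an admissible $t$ and take $\eps$ small. Implicit constants depend only on $G$ and $t$. In particular, they depend neither on the $p_i$ nor on $j$.

\subsection{The rank of the holomorphic derivative}

Let $\cV=f^*T^{1,0}\bX$. At a point where $\varphi_+$ has rank one, choose a $K$-frame in which it is a multiple of $e$. The stabilizer $K_0\subset K$ of the line $\bC e$ fixes $h$. We therefore get well defined orthogonal splittings
\[\cV=\cV_0\oplus\cV_1\oplus\cV_2,\qquad\varphi_-=\psi_0+\psi_1+\psi_2,\]
where $\varphi_+$ spans $\cV_0$ and $\psi_\nu$ has $\zeta$-weight $-\nu$. Using $B$, we regard $\psi_\nu$ as an element of $\cV_\nu^*$. Let $\beta=\beta_{\varphi_+}$.

\begin{Prop}\label{prop:rank}
Let $\rho$ be $\eps$-extremal, and let $f$ be an equivariant harmonic map for any $j\in\cT(\Gamma)$. Then $\varphi_+$ has rank one at every point, and
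\begin{equation}\label{eq:L2}
\int_X|\beta|^2+|\psi_1|^2+2|\psi_2|^2=\pi\big(|\chi|-\tau(\rho)\big)<\pi\eps.
\end{equation}
\end{Prop}
\begin{proof}
Since $\tau(\rho)>0$, the maximal rank $m$ of $\varphi_+$ is at least one. Put $\sigma=\Delta_m(\varphi_+)$. At a point of rank $m$, choose a frame in which $\varphi_+=\lambda_1e_1+\dots+\lambda_me_m$. Then $\sigma$ is a highest weight vector, so
\begin{equation}\label{eq:moment}
\frac{\langle[\varphi,\varphi^*]\sigma,\sigma\rangle}{|\sigma|^2}=B(H_m,[\varphi,\varphi^*])=\langle[H_m,\varphi],\varphi\rangle\geq2|\varphi_+|^2-2|\varphi_-|^2.
\end{equation}
Together with \eqref{eq:toledo}, \eqref{eq:bochner} and \eqref{eq:PL}, this gives
\begin{equation}\label{eq:MW}
\tau(\rho)\leq m|\chi|-Z(\sigma).
\end{equation}

We now bound the order of $\sigma$ at the $i$-th cone point. Write $p=p_i$, and take a coordinate in which $c_i$ acts by $z\mapsto e^{2\pi\ii/p}z$. The element $y=R(2\pi/p)u_i$ has no fixed vector in $\fp$, so $o$ is its only fixed point in $\bX$. Hence $c_i$ acts on the fiber over $z=0$ by a $K$-conjugate of $y$. Choose a local holomorphic trivialization of the $K_\bC$-bundle in which $c_i$ acts by the constant $y$. By equivariance,
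\[z\varphi_+(z)=\sum_{n\geq1}v_nz^n,\qquad y\,v_n=e^{2\pi\ii n/p}v_n.\]
Write $t_i=e^{2\pi\ii a_i}$ with $0<a_i<1$. Then $a_i$ is $(1-b_i)/2$ or $1-b_i/2$. The eigenvalues of $y$ have arguments
\[2\pi/p\ \text{ on }V_0,\qquad2\pi a_i+O(\eps)\ \text{ on }V_1,\qquad2\pi(1-b_i)+O(\eps)\ \text{ on }V_2.\]
It follows that, for some $\mu_i=1-b_i-O(\eps)$, the $V_\nu$-component of $z\varphi_+$ is $O(|z|^{\nu\mu_ip/2})$. In other words,
\[z\varphi_+(z)=\exp\big(\tfrac12\mu_ip\log|z|\cdot\zeta\big)\,v(z)\]
with $v$ bounded near $0$. Apply $\Delta_m$, which is equivariant. By Lemma~\ref{lem:weights}, we get $z^m\sigma=O(|z|^{(m-1)\mu_ip})$. Summing over the cone points and using $\sum b_i=1$,
\[Z(\sigma)\geq(m-1)(k-1)-m\sum_i\frac1{p_i}-O(\eps).\]
Now \eqref{eq:MW} gives $\tau(\rho)\leq k-1-m+O(\eps)$. Since $\tau(\rho)>k-2-O(\eps)$, we conclude that $m=1$.

By \eqref{eq:MW} again, $Z(\varphi_+)<\eps$. A zero at an ordinary point would contribute at least $1$. For a zero at the $i$-th cone point, the first nonzero term $v_nz^n$ would have $n\geq p+1$ or $n\geq\mu_ip/2$. It would contribute $(n-1)/p>\eps$. So $\varphi_+$ has no zero.

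Finally, for $m=1$ the left side of \eqref{eq:moment} equals $2|\varphi_+|^2-2|\psi_0|^2-|\psi_1|^2$. Integrating \eqref{eq:bochner} and subtracting \eqref{eq:toledo} gives \eqref{eq:L2}.
\end{proof}

\subsection{Minimal surfaces}

Assume from now on that $f$ is minimal. Since $B(\varphi,\varphi)=2B(\varphi_+,\psi_0)$, we have $\psi_0=0$. The function $w=\log(|\varphi_+|^2/g)$ is smooth on $X$, and \eqref{eq:bochner} becomes
\begin{equation}\label{eq:gauss}
w_{z\bar z}=2g(e^w-1)+|\beta|^2-|\psi_1|^2.
\end{equation}

\begin{Lem}\label{lem:lip}
The map $f:\bH^2\to\bX$ is Lipschitz, with a constant depending only on $G$.
\end{Lem}
\begin{proof}
The element $\varphi=\varphi_++\psi_1+\psi_2$ has nonpositive $\zeta$-weights, and its component of weight zero is nilpotent. So $\varphi$ is nilpotent. A nonzero nilpotent element does not commute with its adjoint. By compactness and homogeneity, $|[\varphi,\varphi^*]|^2\geq c|\varphi|^4$ for some $c>0$. Formula \eqref{eq:bochner} with $\sigma=\varphi$ gives $(\log|\varphi|^2)_{z\bar z}\geq c|\varphi|^2$. At a maximum of $|\varphi|^2/g$, we obtain $c|\varphi|^2\leq2g$.
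\end{proof}

Give $\cV_\nu$ the connection obtained by projecting $\nabla$, and give $\cK$ the connection of the hyperbolic metric. Put
\[\mathcal A=\cV_0\otimes\cK,\qquad\mathcal B=\cV_2\oplus(\cV_1\otimes\cV_1\otimes\cV_0^*).\]

\begin{Lem}\label{lem:holonomy}
Suppose that a simple closed curve on $X$ bounds a disc whose cone points are indexed by $I\subset\{1,\dots,k\}$. Its holonomy is $1+O(\eps)$ on $\mathcal A$ and $\lambda_I^{\pm1}\,\mathrm{Id}+O(\eps)$ on $\mathcal B$, where
\[\lambda_I=\exp\Big(2\pi\ii\sum_{i\in I}b_i\Big)\]
and the sign depends on the orientation. If $I$ is nonempty and proper, then $\lambda_I\neq1$.
\end{Lem}
\begin{proof}
We first show that both curvatures are $O(\eps)$ in $L^1$.

The curvature of $\mathcal A$ is $-w_{z\bar z}$. Multiply \eqref{eq:gauss} by $\tanh(nw)$, integrate by parts and let $n\to\infty$. By \eqref{eq:L2},
\[\int_X2g|e^w-1|\leq\int_X|\beta|^2+|\psi_1|^2<\pi\eps.\]
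Hence $\int|w_{z\bar z}|<2\pi\eps$.

The line bundle $\cV_0$ reduces the structure group to $K_0$, whose Lie algebra is $\ii\bR h\oplus\fc$. Write $\nabla=\nabla^0+A$, where $\nabla^0$ is the projected $K_0$-connection. Then $|A|=O(|\beta|)$. By \eqref{eq:hitchin},
\[[\nabla^0_z,\nabla^0_{\bar z}]=-|\varphi_+|^2h+O(|\varphi_-|^2+|\beta|^2).\]
The element $h$ acts trivially on $\mathcal B$. So \eqref{eq:L2} gives the bound for $\mathcal B$.

At the $i$-th cone point, $c_i$ acts trivially on $\mathcal A$, since $\varphi_+dz$ is invariant and nonzero there. For the same reason, the fiber of $\cV_0$ is the eigenline $V_0$ of $R(2\pi/p_i)u_i$, so the fiber of $\cV_\nu$ is $V_\nu$. Thus $c_i$ acts on $\mathcal B$ by $t_i^2\,\mathrm{Id}+O(\eps)$.

For a unitary connection, the holonomy around a disc without cone points differs from the identity by at most the $L^1$ norm of the curvature on the disc. Apply this after cutting the given disc along arcs to its cone points. Up to $O(\eps)$, the boundary holonomy or its inverse is a product of unitary conjugates of the actions of the $c_i$, $i\in I$. This gives the formulas. The last assertion follows from $0<\sum_Ib_i<1$.
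\end{proof}

We can now prove the main estimate.

\begin{Prop}\label{prop:flat}
Given $R_0$, the following holds for all sufficiently small $\eps$. Let $f$ be a minimal map, equivariant for an $\eps$-extremal representation and any $j\in\cT(\Gamma)$. On every ball of radius $R_0$, the map $f$ is within distance $1$ of an isometry from $\bH^2$ onto a translate of $\bD$.
\end{Prop}
\begin{proof}
Consider a sequence $(\Gamma_n,j_n,\rho_n,f_n)$ with $\eps_n\to0$. Let $m_n$ be the maximum of $(|\beta|+|\varphi_-|)/\sqrt g$, attained at $x_n\in\bH^2$. We claim that $m_n\to0$. Suppose instead that $m_n$ is bounded below by a positive number along a subsequence.

\emph{Passing to a limit.} By Lemma~\ref{lem:lip} and elliptic regularity, the fields $\varphi_n$ and the curvatures of $\nabla_n$ are uniformly bounded, together with all their covariant derivatives. This remains true after we multiply the hyperbolic metric by $m_n^2$. In the rescaled metrics, based at $x_n$, a subsequence of the planes converges to a hyperbolic or Euclidean plane with a base point $x$. In radial gauges, a further subsequence of $(\nabla_n,\varphi_n)$ converges smoothly on compact sets.

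The line fields $\cV_0$ are holomorphic sections of the projectivized bundles, and their covariant derivatives are bounded in the rescaled metrics. They also subconverge smoothly, and so do the splittings. We keep the same notation for the limits. In the limit, $\varphi_-$ takes values in $\cV_1^*\oplus\cV_2^*$, and
\begin{equation}\label{eq:nonzero}
(\beta(x),\varphi_-(x))\neq(0,0).
\end{equation}
After passing to a subsequence, we are in one of two cases.

\emph{Case 1: a ball around $x_n$ of fixed rescaled radius embeds in $X_n$.} The integral in \eqref{eq:L2} is conformally invariant and tends to zero. So $\beta$ and $\varphi_-$ vanish near $x$, contradicting \eqref{eq:nonzero}.

\emph{Case 2: there are $\gamma_n\in\Gamma_n\setminus\{1\}$ whose rescaled displacement at $x_n$ tends to zero.} Their hyperbolic displacement tends to zero as well. Without increasing it, we may take $\gamma_n$ to be a primitive hyperbolic element or a conjugate of some $c_i$. Let $\eta_n$ be the arc from $x_n$ to $\gamma_nx_n$ along the equidistant curve or circle preserved by $\gamma_n$. Its rescaled length tends to zero. Since $p_i\to\infty$, so does its total geodesic curvature. Hence $\gamma_n$ converges to the identity of the limit plane.

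By the collar lemma for hyperbolic cone surfaces \cite{DP}, for large $n$ the arc $\eta_n$ projects to a simple closed curve on $X_n$. This curve surrounds a single cone point or is parallel to a simple closed geodesic. As $X_n$ is a sphere, it bounds a disc containing a nonempty proper set $I$ of cone points. We may assume that $I$ is independent of $n$.

The actions of $\gamma_n$ on $\cV$ subconverge to a parallel unitary automorphism $u$ of the limit bundle, covering the identity. It preserves the splitting and fixes $\varphi_-$. The arcs $\eta_n$ shrink to $x$, so the holonomies along their projections converge to the action of $u^{-1}$ on the fibers over $x$. By Lemma~\ref{lem:holonomy}, $u$ acts trivially on $\cV_0|_x$, and by the scalar $\lambda_I^{\pm1}\neq1$ on $\cV_2|_x$ and on $(\cV_1\otimes\cV_1)|_x$.

Thus $1$ is a simple eigenvalue of $u$ at $x$, with eigenline $\cV_0|_x$. Since $u$ is parallel, its eigenvalues are constant. By continuity, $\cV_0=\ker(u-1)$ everywhere. This line field is therefore parallel, so $\beta=0$. Also, $u$ has no nonzero fixed vector in $\cV_1^*\oplus\cV_2^*$, so $\varphi_-=0$. This contradicts \eqref{eq:nonzero} and proves the claim.

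\emph{Conclusion.} The maximum principle applied to \eqref{eq:gauss} gives $|e^w-1|\leq m_n^2/2$. Now take arbitrary base points, do not rescale, and normalize the $f_n$ by elements of $G$. A subsequence converges smoothly to a harmonic map with $\varphi_-=0$, $\beta=0$ and $|\varphi_+|^2=g$. For this map, $\varphi_+dz$ is a parallel section of $\cV\otimes\cK$ of rank one. So the limit is a totally geodesic isometric embedding tangent to a translate of $\bD$, and its image is that translate. The proposition follows.
\end{proof}

\section{Higher Teichm\"uller spaces}

\subsection{Components of Anosov representations}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Take $R_0$ from (A2) and $\eps$ from Proposition~\ref{prop:flat}. Let $\mathcal C$ be a component of $\Hom(\Gamma,G)$ consisting of $\eps$-extremal representations.

Suppose that $\rho\in\mathcal C$ has an equivariant minimal map $f$ for some $j$. By Proposition~\ref{prop:flat} and (A2),
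\[\alpha\big(\vec d(f(x),f(y))\big)\geq c\,d(x,y)-c'\qquad\text{for all }x,y\in\bH^2.\]
Take $y=\gamma^nx$, divide by $n$ and let $n\to\infty$. Together with Lemma~\ref{lem:lip}, this gives \eqref{eq:lengths} with a uniform constant $M$.

Let $\mathcal C'\subset\mathcal C$ be the set of representations satisfying \eqref{eq:lengths}, with this $M$, for some $j\in\cT(\Gamma)$. It is nonempty by Lemma~\ref{lem:start}.

The set $\mathcal C'$ is closed. Indeed, let $\rho_n\to\rho$ with $\rho_n\in\mathcal C'$, and let $j_n$ be the corresponding hyperbolic structures. For each $\gamma$, the lengths $\ell_{j_n}(\gamma)\leq M\ell_{\rho_n}(\gamma)$ are bounded. Hence $j_n$ subconverges in $\cT(\Gamma)$, and \eqref{eq:lengths} passes to the limit.

The set $\mathcal C'$ is also open, because it equals the set of $P$-Anosov representations in $\mathcal C$. One inclusion is (A1). Conversely, let $\rho\in\mathcal C$ be $P$-Anosov. Its semisimplification is a limit of conjugates of $\rho$, so it lies in $\mathcal C$ and has the same Jordan projections. It is Anosov by (A1), and has a minimal map by (A3). So it satisfies \eqref{eq:lengths}, and hence so does $\rho$.

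Therefore $\mathcal C'=\mathcal C$. An Anosov representation has finite kernel, and $\Gamma$ has no nontrivial finite normal subgroup, so every $\rho\in\mathcal C$ is faithful. The inequality $\tau\leq|\chi|$ follows from \eqref{eq:L2}, since $\tau$ is constant on $\mathcal C$.
\end{proof}

\subsection{Zariski dense representations}

It remains to find extremal representations which are Zariski dense. We obtain them by perturbing a representation of the free group $F=\langle c_1,\dots,c_k\mid c_1\cdots c_k=1\rangle$. Admissible tuples with $t_1\cdots t_k=(-1)^k$ exist: take $t_1=e^{-\pi\ii/k}$ and $t_i=-e^{-\pi\ii/k}$ for $i\geq2$.

\begin{Prop}\label{prop:exist}
Let $t$ be admissible with $t_1\cdots t_k=(-1)^k$, and let $\eps>0$. If all $p_i$ are large enough, $\Gamma$ has a Zariski dense $\eps$-extremal representation for which the $\rho(c_i)$ are regular elements of $G$.
\end{Prop}
\begin{proof}
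Choose a positively oriented finite area hyperbolic structure on the sphere with $k$ punctures. Lift its peripheral holonomies to unipotent elements $n_i\in L$. Then $n_1\cdots n_k=(-1)^k$, so $\rho_0(c_i)=n_it_i$ defines a representation of $F$. For $\rho$ near $\rho_0$, Lemma~\ref{lem:perturb}(i) gives
\[\rho(c_i)=g_il_iu_ig_i^{-1},\]
with $(g_i,l_i,u_i)$ near $(1,n_i,t_i)$ and analytic in $\rho$. The traces of the $l_i$ have independent differentials at $\rho_0$. This is already true for deformations inside $L$, by the argument of Lemma~\ref{lem:perturb}(ii). Hence
\[N=\{\rho\text{ near }\rho_0\mid\operatorname{tr}l_1=\dots=\operatorname{tr}l_k=2\}\]
is a submanifold of codimension $k$ in $\Hom(F,G)=G^{k-1}$.

\emph{Step 1: $N$ contains Zariski dense representations arbitrarily near $\rho_0$.} The Zariski closure of $\rho_0(F)$ lies in $LC$ and contains $L$ and the $t_i$. It is reductive, and its centralizer has Lie algebra $\fc$, so it lies in no proper parabolic subgroup. By compactness of flag manifolds, the same holds near $\rho_0$. Nearby representations thus have reductive Zariski closure.

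There are countably many conjugacy classes of proper reductive algebraic subgroups $H$. Let $d$ be the codimension of $H$. The Lie algebra of $H$ acts faithfully and orthogonally on its orthogonal complement, so $\dim G\leq d+d(d-1)/2$. As $\dim G\geq8$, we have $d\geq4$. The representations conjugate into $H$ form a semialgebraic set of codimension at least $(k-2)d>k$. Countably many such sets cannot cover an open subset of $N$.

\emph{Step 2: closing the cusps.} Fix a Zariski dense $\rho_1\in N$ very close to $\rho_0$, with data $(g_i,l_i,u_i)$. For large $p_i$, the parabolic element $l_i$ is close to a conjugate $l_i'$ of $R(2\pi/p_i)$ in $L$. In a maximal torus of $C$ containing $u_i$, the $C$-regular solutions of $u^{p_i}=-1$ become dense as $p_i\to\infty$. Choose such a solution $u_i'$ near $u_i$. Then $l_i'u_i'$ is regular in $G$, and $(l_i'u_i')^{p_i}=1$.

By Lemma~\ref{lem:perturb}(ii), there is $\rho$ near $\rho_1$ with $\rho(c_i)$ conjugate to $l_i'u_i'$. It factors through $\Gamma$. It is Zariski dense, since this is an open condition.

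\emph{Step 3: the Toledo invariant.} Let $S$ be the complement of small discs around the cone points. For $\rho$ near $\rho_0$, choose equivariant maps $\widetilde S\to\bX$, piecewise smooth and varying smoothly with $\rho$. Choose them to send the boundary line preserved by $c_i$ to the broken geodesic through the points $g_il_i^n\,o$, $n\in\mathbb Z$, and to take values in $\bD$ when $\rho=\rho_0$.

If $l_i$ is conjugate to $R(2\pi/p_i)$, extend over the $i$-th disc by coning off to the fixed point. This adds to $\int f^*\omega$ the signed area of the triangle in $\bD$ whose vertices are $o$, $l_io$ and the fixed point of $l_i$. That area is continuous as the fixed point tends to $\partial\bD$. For $\rho_0$, the total is the area $2\pi(k-2)$ of the cusped surface. Hence $\tau(\rho)>k-2-\eps>|\chi|-\eps$ once $\rho$ is close enough to $\rho_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
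Fix $t$ as in Proposition~\ref{prop:exist} and $\eps$ as in Theorem~\ref{thm:criterion}. Let $\mathcal C$ be the component of the representation given by Proposition~\ref{prop:exist}. Then (i) is Theorem~\ref{thm:criterion}.

The conjugacy class of each $\rho(c_i)$ has dimension $\dim G-\rk G_\bC$. At a Zariski dense point, the product map on these $k$ classes is a submersion to $G$, and $G$ acts freely and properly near the orbit. This gives (ii).

On $\mathcal C$ we have $0<\tau\leq|\chi|$, so $\tau$ is not maximal if $r\geq2$. If $r=1$, then $G=\PU(n,1)$ with $n\geq2$ is not of tube type. Its maximal representations are never Zariski dense \cite{BIW}, so again $\tau$ is not maximal. By the classification of positive structures \cite{GW}, a positive representation of a surface subgroup into a Hermitian group is maximal, or is a Hitchin representation into $\PSp(2n,\bR)$. The latter are maximal too. This proves (iii).

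If $k=3$, then $\cT(\Gamma)$ is a point and $X$ has no nonzero holomorphic quadratic differential. So every reductive $\rho\in\mathcal C$ has a minimal map. By Lemma~\ref{lem:lip}, $\rho$ can be conjugated into a fixed compact subset of $\mathcal C$. This proves (iv).
\end{proof}

\subsection{Surfaces with boundary}

Suppose that $\rho:\pi_1S\to G$ satisfies the boundary condition of Theorem~\ref{thm:boundary}. The fixed set of $u_i$ in $\bX$ is $\bD$, so $\rho(c_i)$ has a unique translation axis. In this situation the Toledo invariant of \cite{BIW} is
\[\tau(\rho)=\frac1{2\pi}\int_Sf^*\omega,\]
where $f$ is equivariant and sends the boundary lines of $\widetilde S$ to the corresponding axes.

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
By Lemma~\ref{lem:perturb}(i), the boundary condition is open and $\tau$ is continuous where it holds. So $\mathcal U$ is open. The form $\omega$ is a multiple of the curvature of the canonical bundle of $\bX$. Hence $\tau$ is determined, modulo a discrete subgroup of $\bR$, by the holonomies of this bundle along the axes. These depend only on the conjugacy classes of the $\rho(c_i)$. So $\tau$ is locally constant on each relative representation variety, and $\mathcal U$ is a union of components of these.

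Let $t_1\cdots t_k=(-1)^k$. Take a hyperbolic structure on $S$ with geodesic boundary, lift its boundary holonomies to elements $l_i\in L$ of positive trace, and put $\rho(c_i)=l_it_i$. Then $\tau(\rho)=k-2$, so $\mathcal U\neq\emptyset$.

To prove the Anosov property, we cap off each boundary component with a disc having two cone points of the same large order $p$. This embeds $\pi_1S$ in a group $\Gamma$ with $2k$ cone points. Put
\[t_i'=e^{-\pi\ii b_i/2},\qquad t_i''=-t_i/t_i'.\]
The tuple $(t_1',t_1'',\dots,t_k',t_k'')$ is admissible. Let $\eps$ be less than the constant which Theorem~\ref{thm:criterion} provides for it.

Let $\rho\in\mathcal U$. Suppose first that $u_i=-u_i'u_i''$, where $u_i',u_i''\in C$ are solutions of $u^p=-1$ within $\eps$ of $t_i',t_i''$, and $p>1/\eps$. A positively oriented hyperbolic disc with two cone points of order $p$ exists for every length of its geodesic boundary. It gives a factorization $l_i=-l_i'l_i''$ in $L$, with both factors conjugate to $R(2\pi/p)$. Hence
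\[l_iu_i=(l_i'u_i')(l_i''u_i''),\]
and $\rho$ extends to $\Gamma$. Each cap adds $1-2/p$ to the Toledo invariant and to the absolute value of the Euler characteristic. So the extension is $\eps$-extremal. By Theorem~\ref{thm:criterion}, we have $\tau(\rho)\leq k-2$, and \eqref{eq:lengths} holds on $\pi_1S$ for a hyperbolic structure $j$ on $S$ with geodesic boundary.

The representations just treated are dense in $\mathcal U$. Indeed, Zariski dense representations are dense in $\Hom(\pi_1S,G)$. Near one of them, Lemma~\ref{lem:perturb}(ii) lets us perturb the $u_i$ freely. Finally, the solutions of $u^p=-1$ become dense in each maximal torus of $C$.

So any $\rho\in\mathcal U$ is a limit of representations $\rho_n$ satisfying \eqref{eq:lengths} for hyperbolic structures $j_n$ on $S$, with a fixed $M$. For each $\gamma$ the lengths $\ell_{j_n}(\gamma)$ are bounded above, and the boundary lengths are bounded below. Hence $j_n$ subconverges to a structure with geodesic boundary, for which $\rho$ satisfies \eqref{eq:lengths}. By (A1), $\rho$ is $P$-Anosov. We also get $0<\tau(\rho)\leq k-2$, so non-maximality follows as in the proof of Theorem~\ref{thm:main}.
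\end{proof}

\appendix
\section{The complex hyperbolic plane}\label{app}

We describe the new components for $G=\PU(2,1)$, and check that they do not come from a cyclic order.

\begin{Prop}
Let $G=\PU(2,1)$ and let $\eps$ be small. Fix the conjugacy classes of the $\rho(c_i)$ and the Toledo invariant $\tau<|\chi|$ of an $\eps$-extremal representation. The part of the character variety with these invariants is homeomorphic to $\bC^{k-3}\times\mathbb{CP}^{2k-5}$.
\end{Prop}
\begin{proof}
Fix $X$ and put $\delta=|\chi|-\tau\in(0,\eps)$. By the equivariant nonabelian Hodge correspondence \cite{GPW}, the space in question is the moduli space of polystable Higgs bundles
\[\mathcal O\oplus\cV,\qquad\varphi_+:\mathcal O\to\cV\otimes\cK,\qquad\varphi_-:\cV\to\cK.\]
Here $\cV$ has rank two, degree $-3\tau/2$ and prescribed isotropy. By Proposition~\ref{prop:rank}, $\varphi_+$ embeds $\cK^{-1}$ in $\cV$. The quotient $\mathcal N$ has prescribed isotropy and degree $-\tau/2+\delta$. Since $X$ has genus zero, this determines $\mathcal N$.

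Given $q=\varphi_-\varphi_+\in H^0(\cK^2)\cong\bC^{k-3}$, the remaining data are classified by the hypercohomology group
\[E_q=\mathbf H^1\big(\mathcal N^{-1}\cK^{-1}\xrightarrow{\ q\ }\mathcal N^{-1}\cK\big),\]
up to the scaling action of $\operatorname{Aut}\mathcal N=\bC^*$. The zero class corresponds to a splitting $\mathcal N\to\cV$ killed by $\varphi_-$. The groups $\mathbf H^0$ and $\mathbf H^2$ vanish, because $\mathcal N^{-1}\cK^{-1}$ and $\mathcal N$ have negative degree. At each cone point, the least vanishing order of an invariant local section is larger by two for $\mathcal N^{-1}\cK^{-1}$ than for $\mathcal N^{-1}\cK$. By Riemann--Roch,
\[\dim E_q=2|\chi|+2\sum_i1/p_i=2k-4.\]

We now test stability. The total slope is $-\tau/2$. The subbundles $\mathcal O\oplus\cK^{-1}$, $\cK^{-1}$ and $\cV$ have smaller slope. Any other proper invariant subbundle compatible with the decomposition is a line subbundle of $\ker\varphi_-$ which maps nontrivially to $\mathcal N$. If this map is an isomorphism, the class is zero and the subbundle destabilizes. Otherwise the map has a zero. Since the two isotropy eigenvalues of $\cV$ are a definite distance apart, this zero lowers the degree by more than $\eps>\delta$.

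So the Higgs bundle is stable if its class is nonzero, and unstable otherwise. The moduli space is the projectivization of a vector bundle of rank $2k-4$ over $\bC^{k-3}$.
\end{proof}

Recall from \cite{BT1} that a partial cyclic order is a relation on triples which is invariant under cyclic permutations, never holds for both $(a,b,c)$ and $(c,b,a)$, and holds for $(a,b,d)$ whenever it holds for $(a,b,c)$ and $(a,c,d)$.

\begin{Prop}
Let $n\geq2$ and let $\rho:\Gamma\to\PU(n,1)$ be Anosov and Zariski dense. Its boundary map is not increasing for any $\PU(n,1)$-invariant partial cyclic order on $\partial\bH^n_\bC$.
\end{Prop}
\begin{proof}
Identify $\partial\bH^n_\bC\setminus\{\infty\}$ with the Heisenberg group $\bC^{n-1}\times\bR$. Given an invariant order, let $J$ be the set of $x$ such that $(0,x,\infty)$ is ordered. By the axioms, $J$ is a semigroup which does not contain $0$. It is invariant under dilations and under $\mathrm U(n-1)$.

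Suppose that $(v,a)\in J$ with $v\neq0$. The ordered product of the elements $(e^{\pm2\pi\ii\nu/m}v,a)$, $\nu=1,\dots,m$, is central. Its last coordinate is $ma\pm A_m$, where $A_m$ is proportional to the area of the regular $m$-gon of side $|v|$ and so grows like $m^2$. Thus $J$ contains central elements of both signs. After a dilation their product is $0$, a contradiction.

Hence every ordered triple lies in the boundary of a complex geodesic. The image of an increasing boundary map would lie in one such circle, which $\rho(\Gamma)$ would preserve. This contradicts Zariski density.
\end{proof}

\end{document}
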